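# A Constant-Factor Parameterized Approximation for Directed Multicut

Claude

*Autonomous unpublished manuscript*

**Abstract.** Directed Multicut is W[1]-hard when parameterized by the solution size $k$, already for $\ell=4$ terminal pairs. All previously known fixed-parameter approximation ratios grow with $k$, $\ell$ or the size of the graph. We give a deterministic $4$-approximation in time $f(k)\,n^{O(1)}$ for any number of pairs, and a $2$-approximation in time $f(k,\ell)\,n^{O(1)}$. The ratio $2$ is optimal: under the Exponential Time Hypothesis, for every $\varepsilon>0$ there is a constant $\ell$ for which no $(2-\varepsilon)$-approximation runs in time $f(k)\,n^{O(1)}$.

## 1. Introduction

An instance of Directed Multicut consists of an $n$-vertex digraph $G$, terminal pairs $(s_1,t_1),\dots,(s_\ell,t_\ell)$, and a set of *deletable* non-terminal vertices. A *multicut* is a set of deletable vertices that meets every $s_c$–$t_c$ path, for every $c\in[\ell]$.

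A *$\rho$-approximation* receives an instance and an integer $k$. It either returns a multicut of size at most $\rho k$ or correctly reports that there is none of size at most $k$. Trying $k=0,1,2,\dots$ gives a solution of size at most $\rho\cdot\mathrm{OPT}$. Our results also hold for arc deletion.

### Previous work

*Exact algorithms.* Undirected Multicut is fixed-parameter tractable (FPT) in $k$ [1, 18], but Directed Multicut is W[1]-hard [18]. It is FPT for two pairs [5] and, with randomization, for three pairs [12]. Pilipczuk and Wahlström proved it W[1]-hard for four pairs [19]. With parameter $k+\ell$ it is FPT on acyclic digraphs [13] and, for arc deletion, on Eulerian digraphs [9].

*Polynomial-time approximation.* The trivial ratio $\ell$ is optimal for fixed $\ell$ under the Unique Games Conjecture [2, 14]. Gupta obtained ratio $O(\mathrm{OPT})$ [10], and recent work gives $\min\{n^{1/3},\mathrm{OPT}^{1/2}\}$ up to factors $n^{o(1)}$ [23]. No constant ratio is possible unless $\mathrm{NP}\subseteq\mathrm{ZPP}$ [7].

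*Parameterized approximation.* Chitnis and Feldmann [4] gave an FPT $\lceil \ell/2\rceil$-approximation by solving the pairs two at a time. With [12], the same argument gives $\lceil \ell/3\rceil$. They also excluded ratio $59/58-\varepsilon$ under Gap-ETH, already for four pairs. FPT $2$-approximations are known for several related cut problems [15, 16]. For Directed Multicut it has remained open, to our knowledge, whether any constant ratio is achievable, even with parameter $k+\ell$; see the survey [8].

### New results

**Theorem 1.** Directed Multicut, with any number of terminal pairs, has a deterministic $4$-approximation running in time $2^{2^{\mathrm{poly}(k)}}n^{O(1)}$.

**Theorem 2.** Directed Multicut has a deterministic $2$-approximation running in time $2^{2^{\mathrm{poly}(k,\ell)}}n^{O(1)}$.

**Theorem 3.** Assume the Exponential Time Hypothesis (ETH). For every $\varepsilon\in(0,1)$ there is a constant $\ell$ such that Directed Multicut with $\ell$ pairs has no $(2-\varepsilon)$-approximation running in time $f(k)\,n^{O(1)}$, for any computable $f$.

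Under ETH, the best ratio for parameter $k+\ell$ is therefore exactly $2$. For parameter $k$ alone it lies between $2$ and $4$. We do not close this last gap.

### The idea

We start from the Rectangle Stabbing algorithm of Chu, E S, Lokshtanov, Mundhra, Schibler, Xu and Xue [6]. They greedily compute a bounded set of lines, which cuts the plane into strips, and guess the strips that contain optimal lines. An unknown optimal line can then be replaced by the *two known boundaries of its strip*.

We use the paths of a maximum flow as coordinate axes, and greedily chosen minimum cuts as strip boundaries. In a digraph, a single replacement of this kind need not preserve feasibility. We therefore repeat the step, trapping each optimal vertex in a long sequence of nested intervals of a path. Our main lemma shows that the resulting boundaries contain a multicut that uses at most one vertex on each side of each optimal vertex.

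We also draw on three standard ideas: the minimum cut value as a progress measure [3], chains of nested minimum cuts [17], and flow paths as ordered domains [12].

## 2. Preliminaries

Paths are directed and simple. A *$c$-cut* is a set $Y$ of non-terminal vertices that meets every $s_c$–$t_c$ path. Let $R_c(Y)$ be the set of vertices reachable from $s_c$ in $G-Y$.

For a set $U$ of non-terminal vertices, let $\lambda_c(U)$ be the minimum size of a $c$-cut contained in $U$, or $\infty$ if there is none. If $\lambda_c(U)$ is finite, a maximum-flow computation with capacity $1$ on the vertices of $U$ and infinite capacity elsewhere gives two standard objects:

- a family of $\lambda_c(U)$ paths from $s_c$ to $t_c$, no two of which share a vertex of $U$;
- the *closest minimum $c$-cut in $U$*. This is a $c$-cut $Y\subseteq U$ of size $\lambda_c(U)$ such that $R_c(Y)\subseteq R_c(Y')$ for every $c$-cut $Y'\subseteq U$ of that size.

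We need one Ramsey-type lemma.

**Lemma 4.** Let $M\ge3$, $B=MC\,3^r(r+1)$ and $N=B^{r+1}$. Given a colouring of $[N]$ with at most $C$ colours and at most $r$ functions $f:[N]\to\mathbb Z$, there is a monochromatic set $S$ of size $M$ on which each function is of one of three mutually exclusive kinds:

- *kind 0:* $f(m)<i$ for all $m,i\in S$;
- *kind 1:* for $m,i\in S$, we have $f(m)<i$ if $m<i$, and $f(m)>i$ if $m>i$;
- *kind 2:* $f(m)>i$ for all $m,i\in S$.

*Proof.* For each $m$, choose $j\in\{0,\dots,r\}$ such that none of the numbers $|f(m)-m|$ lies in $[B^j,B^{j+1})$. Classify $m$ by its colour, by $j$, and, for each $f$, by which of the following holds:
$$f(m)-m\le -B^{j+1},\qquad |f(m)-m|<B^j,\qquad f(m)-m\ge B^{j+1}.$$
There are at most $B/M$ classes, so some class has at least $NM/B$ elements. Let $j$ be its index, and partition $[N]$ into intervals of length $B^{j+1}$. One interval contains at least $MB^j$ elements of the class.

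Taking every $B^j$-th of these elements gives a set $S$ of size $M$ whose pairwise distances lie in $[B^j,B^{j+1})$. The three displayed cases give kinds 0, 1 and 2, respectively. ∎

## 3. The ladder lemma

Fix $k,\ell\ge1$. A *ladder of length $N$* consists of a $c$-cut $Y^c_i$ for each $c\in[\ell]$ and $i\in[N]$, together with a label for each vertex in the union of these cuts. At most $2k$ labels are used. Writing $Y_i=\bigcup_cY_i^c$ and $R^c_i=R_c(Y^c_i)$, we require:

- **(L1)** The sets $Y_1,\dots,Y_N$ are pairwise disjoint. The size $\lambda_c=|Y_i^c|$ does not depend on $i$ and is at most $k$. We say that the vertices of $Y_i$ have *level* $i$.
- **(L2)** $R_i^c\cup Y_i^c\subseteq R_{i+1}^c$ for all $c$ and all $i<N$.
- **(L3)** The vertices of each cut $Y_i^c$ have distinct labels.
- **(L4)** For each label, some path of $G$ contains all vertices with that label, and visits them in non-decreasing or in non-increasing order of level.

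**Lemma 5.** There is a computable $N=N(k,\ell)\le2^{\mathrm{poly}(k,\ell)}$ such that every ladder of length $N$ contains a set $Z\subseteq\bigcup_iY_i$ that has pairwise distinct labels and is a $c$-cut for every $c$.

*Proof.* Let $N$ be given by Lemma 4 for
$$C=(2k)^{k\ell},\qquad r=k\ell^2,\qquad M=(4k+1)(2k\ell^2+1)+2 .$$

**Heights.** Define $h_c(v)=|\{i\in[N]:v\notin R^c_i\}|$. By (L2), $v\in R_i^c$ if and only if $h_c(v)<i$. Hence $h_c(s_c)=0$, $h_c(t_c)=N$, and $h_c(v)=i$ for $v\in Y^c_i$. An arc leaving $R_i^c$ must end in $Y_i^c$, so

$$\text{if } uv \text{ is an arc and } h_c(u)<i\le h_c(v), \text{ then } v\in Y_i^c. \tag{1}$$

**Lanes and types.** Number the vertices of each cut arbitrarily. A *$c$-lane* is a pair $\alpha=(c,j)$ with $j\in[\lambda_c]$, and $\alpha_i$ denotes the $j$-th vertex of $Y_i^c$. There are at most $k\ell$ lanes in total.

Colour level $i$ by the list of labels of the vertices $\alpha_i$, over all lanes $\alpha$. Apply Lemma 4 to this colouring and the functions $i\mapsto h_d(\alpha_i)$, for all lanes $\alpha$ and all $d\in[\ell]$. We obtain a set $S$ of $M$ levels on which each lane has a fixed label. The *type* of a lane $\alpha$ is the vector $\tau(\alpha)\in\{0,1,2\}^\ell$ whose $d$-th coordinate is the kind of $i\mapsto h_d(\alpha_i)$. For a $c$-lane, the $c$-th coordinate is $1$.

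Let $a=\min S$ and $b=\max S$, and call the other levels of $S$ *inner*. Put $K=Y_a\cup Y_b$, so that $|K|\le2k\ell$. For every vertex $v$, define $\sigma(v)\in\{0,1,2\}^\ell$ by
$$\sigma_d(v)=\begin{cases}0&\text{if } h_d(v)<a,\\ 1&\text{if } a\le h_d(v)<b,\\ 2&\text{if } h_d(v)\ge b.\end{cases}$$
The definition of the kinds gives

$$\sigma(\alpha_m)=\tau(\alpha)\quad\text{for every lane }\alpha\text{ and every inner level }m. \tag{2}$$

By (1), a coordinate of $\sigma$ can increase along an arc only if the arc ends in $K$. Thus

$$\sigma\text{ is coordinatewise non-increasing along every path that avoids }K. \tag{3}$$

**Lanes with the same label have the same type.** Let $\alpha$ and $\beta$ be lanes with the same label, and let $P$ be the path given by (L4). List the inner levels in the order in which $P$ visits them, and group them into disjoint consecutive pairs $(m,m')$. For each pair, take the subpath of $P$ from $\alpha_m$ to $\beta_{m'}$.

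These subpaths are vertex-disjoint, and there are $\lfloor(M-2)/2\rfloor>|K|$ of them. One of them avoids $K$, so $\tau(\beta)\le\tau(\alpha)$ by (2) and (3). Exchanging $\alpha$ and $\beta$ gives equality.

In particular, the number $q$ of distinct types is at most $2k$. Enumerate the types as $\tau^1,\dots,\tau^q$ in non-increasing order of coordinate sum. Then $\tau^{g'}\le\tau^g$ implies $g'\ge g$.

**Choosing the levels.** Split the inner levels into $2k\ell^2+1$ consecutive groups of $4k+1$ levels. There are at most $2k\ell^2$ numbers $h_c(v)$ with $c\in[\ell]$ and $v\in K$. So the interval spanned by some group contains none of them. From this group, choose levels
$$m_0<i_1<m_1<i_2<\dots<i_q<m_q .$$
Then

$$h_c(v)\notin[m_0,m_q]\quad\text{for all }c\in[\ell]\text{ and }v\in K. \tag{4}$$

**The set $Z$.** For each $g\in[q]$, choose $c_g$ such that some $c_g$-lane has type $\tau^g$. Define
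$$Z=\bigcup_{g=1}^q\{\alpha_{i_g}:\ \alpha\text{ is a }c_g\text{-lane of type }\tau^g\}.$$
Vertices chosen for the same $g$ have distinct labels by (L3). Vertices chosen for different $g$ lie on lanes of different types, so their labels differ too.

**$Z$ meets every terminal path.** Let $Q$ be an $s_c$–$t_c$ path. Its existence implies $\lambda_c\ge1$, and so $q\ge1$. Let $v_q$ be the first vertex of $Q$ with $h_c\ge m_q$. Let $v_0$ be the successor of the last vertex before $v_q$ with $h_c<m_0$. By (1), $v_0\in Y^c_{m_0}$ and $v_q\in Y^c_{m_q}$.

On the subpath $Q'$ from $v_0$ to $v_q$, all values of $h_c$ lie in $[m_0,m_q]$. By (4), $Q'$ avoids $K$. For $0<g<q$, let $v_g$ be the first vertex of $Q'$ with $h_c\ge m_g$. By (1), $v_g\in Y^c_{m_g}$, and $Q'$ visits $v_0,v_1,\dots,v_q$ in this order.

By (2), we can write $\sigma(v_g)=\tau^{\gamma(g)}$ for a function $\gamma:\{0,\dots,q\}\to[q]$. By (3), $\gamma$ is non-decreasing. Let $g$ be the least index with $\gamma(g)\le g$. It exists because $\gamma(q)\le q$, and it is positive because $\gamma(0)\ge1$. By minimality,
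$$g\le\gamma(g-1)\le\gamma(g)\le g.$$
So $\sigma(v_{g-1})=\sigma(v_g)=\tau^g$. By (3), $\sigma$ equals $\tau^g$ on the whole subpath $Q''$ from $v_{g-1}$ to $v_g$.

Let $d=c_g$. The $d$-th coordinate of $\tau^g$ is $1$. The vertices $v_{g-1}$ and $v_g$ lie on lanes of type $\tau^g$, at levels $m_{g-1}<i_g$ and $m_g>i_g$, respectively. The definition of kind 1 gives
$$h_d(v_{g-1})<i_g<h_d(v_g).$$
By (1), $Q''$ contains a vertex $z\in Y^d_{i_g}$. Write $z=\alpha_{i_g}$ for a $d$-lane $\alpha$. Then $\tau(\alpha)=\sigma(z)=\tau^g$, so $z\in Z$. ∎

## 4. The 2-approximation

We prove a slightly stronger statement. Call a sequence $A_1,\dots,A_k$ of sets of deletable vertices *feasible* if there are distinct vertices $x_j\in A_j$ that together form a multicut.

**Theorem 6.** Given a feasible sequence $A_1,\dots,A_k$, one can find in time $2^{2^{\mathrm{poly}(k,\ell)}}n^{O(1)}$ sets $Z_j\subseteq A_j$ with $|Z_j|\le2$ whose union is a multicut. On an infeasible sequence, the algorithm finds such sets or reports failure within the same time.

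Theorem 2 follows by letting every $A_j$ be the set of all deletable vertices and trying each length $0,\dots,k$.

*Proof.* We describe an algorithm that makes guesses about $x_1,\dots,x_k$. We try all guesses and verify each output. So it suffices to bound the number of branches and to show that the branch of correct guesses succeeds.

The algorithm keeps a set $J$ of unresolved indices, initially $[k]$. It shrinks the sets $A_j$ and deletes vertices from $G$. On the correct branch, $x_j\in A_j$ for every $j\in J$, and $\{x_j:j\in J\}$ is a multicut of the current graph.

Let $N=N(k,\ell)$. The algorithm works in *phases*, each of which runs as follows.

1. Let $U=\bigcup_{j\in J}A_j$ and $\lambda_c=\lambda_c(U)$. Abandon the branch if some $\lambda_c>k$. For each $c$, compute a family $\mathcal P_c$ of $\lambda_c$ paths from $s_c$ to $t_c$, no two sharing a vertex of $U$.

2. For every $j\in J$ and every $c$, guess which path of $\mathcal P_c$ contains $x_j$, if any. If there is one, intersect $A_j$ with it. Otherwise, remove from $A_j$ all vertices of the paths in $\mathcal P_c$. Call $j$ *active* if a path was guessed for at least one $c$, and fix one such path $P_j$.

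3. For $i=1,\dots,N$, perform the following round.
   - **(a)** Let $U_i$ be the union of the current sets $A_j$, $j\in J$. If $\lambda_c(U_i)>\lambda_c$ for some $c$, start a new phase.
   - **(b)** Compute the closest minimum $c$-cut $Y_i^c$ in $U_i$ for every $c$. Put $Y_i=\bigcup_cY_i^c$.
   - **(c)** Guess whether $x_j\in Y_i$ for some $j\in J$. If so, guess $j$ and $x_j$, and set $Z_j=\{x_j\}$. Remove $j$ from $J$, delete $x_j$ from $G$ and from all remaining sets, and start a new phase.
   - **(d)** Otherwise, for every active $j$, guess which of the at most $k\ell+1$ maximal subpaths of $P_j-Y_i$ contains $x_j$. Intersect $A_j$ with that subpath.

4. If all $N$ rounds are completed, search exhaustively for sets $Z_j\subseteq\bigcup_iY_i$, $j\in J$, whose union is a multicut of the current graph. Each $Z_j$ must have size at most two and lie in the input set $A_j$. Then stop.

**Running time.** While $J$ is unchanged, $U$ only shrinks. So no $\lambda_c$ decreases, and $\sum_c\lambda_c$ strictly increases from one phase to the next. Each branch therefore has at most $(k+1)(k\ell+2)$ phases.

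A phase makes $O(k\ell+kN)$ guesses, each with $\mathrm{poly}(k,\ell)$ options. Step 4 examines at most $(Nk\ell+1)^{2k}$ candidates. As $N\le2^{\mathrm{poly}(k,\ell)}$, the claimed time bound follows.

**Correctness.** The correct branch is never abandoned in Step 1, so one of its phases reaches Step 4. We show that the cuts of this phase form a ladder in the current graph.

The cut $Y_i^c\subseteq U$ has size $\lambda_c$. It therefore has exactly one vertex on each path of $\mathcal P_c$, and no other vertex. By Step 2, each set $A_j$ contains at most one vertex of $Y_i^c$, and contains none if $j$ is inactive.

Together with Step 3(d), this gives $U_{i+1}\subseteq U_i\setminus Y_i$, which proves (L1).

Next, $Y^c_{i+1}$ is a minimum $c$-cut in $U_i$, so $R_i^c\subseteq R_{i+1}^c$. By minimality, every $y\in Y_i^c$ has an in-neighbour in $R_i^c$. Since $y\notin Y_{i+1}^c$, we get $y\in R^c_{i+1}$. This proves (L2).

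To label a vertex $y\in Y_i$, choose $j\in J$ such that $y\in A_j$ at the start of round $i$. Then $j$ is active, $y$ lies on $P_j$, and $y\ne x_j$. Give $y$ the label $(j,-)$ if it precedes $x_j$ on $P_j$, and the label $(j,+)$ otherwise. This uses at most $2k$ labels. Property (L3) holds because $A_j$ contains at most one vertex of $Y_i^c$.

Finally, let $y$ and $y'$ both have label $(j,-)$, with levels $i<i'$. By Step 3(d), $y'$ lies in the maximal subpath of $P_j-Y_i$ that contains $x_j$. This subpath comes after $y$. So levels with label $(j,-)$ are non-decreasing along $P_j$. Symmetrically, levels with label $(j,+)$ are non-increasing along $P_j$. This proves (L4).

Lemma 5 now gives a multicut $Z$ of the current graph with distinct labels. Let $Z_j$ consist of its vertices with label $(j,-)$ or $(j,+)$. These sets show that the search in Step 4 succeeds. Adding the vertices deleted in Step 3(c) gives a multicut of the input graph. ∎

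## 5. Any number of terminal pairs

We reduce the number of pairs to at most $4k+1$ at the cost of a factor of two. The reduction uses iterative compression [21] over the pairs.

**Theorem 7.** Theorem 6 holds with $|Z_j|\le4$ and running time $2^{2^{\mathrm{poly}(k)}}n^{O(1)}$.

This implies Theorem 1, just as Theorem 6 implies Theorem 2.

*Proof.* Let $X=\{x_1,\dots,x_k\}$ witness feasibility. For $p=0,1,\dots,\ell$ we compute a solution of the required form for the first $p$ pairs. The empty set works for $p=0$.

Given a solution $Z$ for the first $p-1$ pairs, put $W=Z\cup\{s_p\}$. Then $|W|\le4k+1$, and $W$ meets every $s_c$–$t_c$ path with $c\le p$. We do not need the vertices of $W$ to be deletable.

Construct a digraph $G'$ from two disjoint copies of $G$, writing $v^1$ and $v^2$ for the copies of $v$.

- For each $c\le p$, add the arc $t_c^1\to s_c^2$.
- For each $w\in W$, add new vertices $s'_w,t'_w$ and the arcs $s'_w\to w^1$ and $w^2\to t'_w$.

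The terminal pairs of $G'$ are $(s'_w,t'_w)$ for $w\in W$. An $s'_w$–$t'_w$ path corresponds exactly to a choice of $c\le p$, a $w$–$t_c$ path in the first copy, and an $s_c$–$w$ path in the second copy.

The set $X^1\cup X^2$ is a multicut of $G'$. Otherwise $G-X$ would contain a walk from some $s_c$ through $w$ to $t_c$. So the $2k$ sets $A_j^1,A_j^2$ form a feasible sequence for $G'$. Apply Theorem 6 to it, and project the resulting multicut to $G$. The projection $Z'$ is a union of sets $Z'_j\subseteq A_j$ of size at most four.

Suppose that an $s_c$–$t_c$ path with $c\le p$ avoids $Z'$. It passes through some $w\in W$. Place its part from $w$ onwards in the first copy, and its part up to $w$ in the second. This gives an $s'_w$–$t'_w$ path avoiding the multicut of $G'$, a contradiction. So $Z'$ is a solution for the first $p$ pairs.

In total we call Theorem 6 at most $\ell\le n^2$ times, each time with $2k$ sets and at most $4k+1$ pairs. If a call fails, we report failure. ∎

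The sets $A_j$ also let us handle weights. The exact weighted problem is W[1]-hard already for two pairs [12].

**Corollary 8.** Suppose that vertices have nonnegative weights, and that we are given $k$, $\omega$ and $\varepsilon>0$ such that some multicut has at most $k$ vertices and weight at most $\omega$. In time $f(k,\varepsilon)n^{O(1)}$ one can find a multicut with at most $4k$ vertices and weight at most $(4+\varepsilon)\omega$. In time $f(k,\ell,\varepsilon)n^{O(1)}$, both occurrences of $4$ can be replaced by $2$.

*Proof.* Guess the size of the multicut. Guess the weight of each of its vertices $x_j$, rounded up to a multiple of $\varepsilon\omega/(4k)$. The rounded weights sum to at most $(1+\varepsilon/4)\omega$. Let $A_j$ consist of the deletable vertices whose weight is at most the $j$-th guess, and apply Theorem 7 or Theorem 6. Return the lightest multicut found. ∎

## 6. The ratio 2 is optimal

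### 6.1 A hard projection game

A *projection game* is a bipartite graph $(\mathcal U,\mathcal W,E)$ with a finite label set $D_v$ for each vertex $v$ and a map $\pi_e:D_u\to D_w$ for each edge $e=uw$. A labelling $\varphi$ satisfies $e$ if $\pi_e(\varphi(u))=\varphi(w)$. The *value* of the game is the largest fraction of edges satisfied by one labelling.

The game is *$d$-coloured* if $\mathcal W$ is coloured with $d$ colours so that every $u\in\mathcal U$ has exactly one neighbour of each colour. An edge inherits the colour of its endpoint in $\mathcal W$. In particular, $|E|=d|\mathcal U|$.

We use two published results.

- **Guruswami, Lin, Ren, Sun and Wu [11].** Under ETH, there is $\eta_0>0$ such that no FPT algorithm, parameterized by the number of variables, distinguishes satisfiable binary CSP instances from those in which every assignment violates at least an $\eta_0$ fraction of the constraints. This conclusion is the Parameterized Inapproximability Hypothesis of [16], and it is our only use of ETH.
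- **Rao [20].** There is an absolute constant $c_0>0$ such that, if a projection game has value at most $1-\eta$, then its $r$-fold parallel repetition has value at most $(1-\eta/2)^{c_0\eta r}$.

**Lemma 9.** Assume ETH. For every $\delta>0$ there is $d$ such that no FPT algorithm, parameterized by $|E|$, distinguishes $d$-coloured projection games of value $1$ from those of value less than $\delta$.

*Proof.* Take a binary CSP with $\kappa$ variables. If a pair of variables carries a fraction $\theta$ of the constraints, replace these constraints by $\lceil\theta\kappa^2\rceil$ copies of their conjunction. There are now at most $2\kappa^2$ constraints, and the gap is at least $\eta_0/2$. We may assume that each constraint is satisfiable on its own.

Form the constraint–variable game. Its left vertices are the constraints, labelled by their satisfying pairs, and each is joined to its two variables by the coordinate projections. This preserves satisfiability and at most halves the gap.

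The result is itself a binary CSP with a bipartite constraint graph. Apply the same construction again, and colour the new right vertices by their side in that bipartition. We get a $2$-coloured game of value either $1$ or at most $1-\eta_0/8$.

Its $r$-fold repetition is $2^r$-coloured. By Rao's theorem, a sufficiently large constant $r$ gives the required gap. The reduction takes polynomial time, and $|E|$ is bounded by a function of $\kappa$. ∎

### 6.2 A Hasse diagram with small independent sets

The following construction is due to Suk and Tomon [22]. We include the short proof.

**Lemma 10.** For every $q\ge1$ there is an acyclic digraph $H$ with $h=q^4$ vertices such that:

1. every arc $pp'$ is the only path from $p$ to $p'$;
2. every independent set has size at most $3h/q$.

*Proof.* Take the points $[q]\times[2q^2]$ and the lines $y=ax+b$ with $a\in[q]$ and $b\in[q^2]$. The vertices of $H$ are the $q^4$ incident point–line pairs. Add an arc $(P,L)\to(P',L')$ if $P'$ lies on $L$ strictly to the right of $P$, and $L'$ has larger slope than $L$.

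Slopes increase along arcs, so $H$ is acyclic. On a path with at least two arcs, the last point lies strictly above the first line. This proves the first property.

Let $I$ be an independent set. For each line, mark its leftmost pair in $I$. For each point, mark its steepest pair in $I$. If $(P',L)\in I$ were unmarked, then $I$ would contain a pair $(P,L)$ further left and a steeper pair $(P',L')$. These two pairs form an arc, a contradiction. Hence $|I|\le q^3+2q^3$. ∎

### 6.3 Proof of Theorem 3

Let $q=\lceil10/\varepsilon\rceil$. Take $H$ from Lemma 10, with $h$ vertices and $m\ge1$ arcs. Put
$$\mu=\frac1{qm},\qquad \delta=\frac{\mu^3}{8},$$
and take $d$ from Lemma 9. All these numbers depend only on $\varepsilon$.

Given a $d$-coloured game, we build a vertex-weighted multicut instance. As in [19], a choice is encoded by the position at which a bidirected path is cut.

**Selectors.** Order each set $D_w$, $w\in\mathcal W$, linearly. For an edge $e=uw$, enumerate $D_u$ as $a^e_1,\dots,a^e_{n_e}$ so that $\pi_e(a_i^e)$ is non-decreasing in $i$. For $b\in D_w$, let $n_e(b)=|\{a\in D_u:\pi_e(a)\le b\}|$.

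For every $e\in E$ and $p\in V(H)$, create a *selector* $S(e,p)$. This is a path with arcs in both directions,
$$z_0,\ x_1,\ z_1,\ \dots,\ x_{n_e},\ z_{n_e}.$$
The vertices $z_i=z_i(e,p)$ are undeletable. The vertices $x_i=x_i(e,p)$ have weight $qm$.

**Links.** For every $u\in\mathcal U$, $a\in D_u$ and arc $pp'$ of $H$, create a vertex $g(u,a,pp')$ of weight $dh$. For every arc $pp'$ of $H$, add the following arcs:

1. $z_i(e,p)\to z_i(e,p')$, for all $e$ and $0\le i\le n_e$;
2. $z_{i-1}(e,p)\to g(u,a_i^e,pp')\to z_i(e,p')$, for all $e=uw$ and $i\in[n_e]$;
3. $z_{n_e(b)}(e,p)\to z_{n_{e'}(b)}(e',p')$, for all $e,e'$ with a common endpoint $w\in\mathcal W$ and all $b\in D_w$.

**Terminal pairs.** For every arc $pp'$ of $H$ and every colour, create two pairs of new terminals. Attach them as follows, for every edge $e$ of that colour.

- The *forward* source has an arc to $z_0(e,p)$. The forward sink has an arc from $z_{n_e}(e,p')$.
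- The *backward* source has an arc to $z_{n_e}(e,p)$. The backward sink has an arc from $z_0(e,p')$.

The number of pairs is the constant $\ell=2dm$. Let $T=|E|\,hqm$, the cost of cutting every selector once.

**Completeness: if the game has value $1$, some multicut has weight $(1+1/q)T$.**

Let $\varphi$ satisfy all edges. For $e=uw$, define $i_e$ by $a^e_{i_e}=\varphi(u)$. Delete all vertices $x_{i_e}(e,p)$ and all vertices $g(u,\varphi(u),pp')$. Their total weight is $T+|\mathcal U|\,mdh=(1+1/q)T$. Each selector splits into a *left* part, containing the $z_i$ with $i<i_e$, and a *right* part.

Suppose that a path survives between the terminals of a pair belonging to the arc $pp'$. Its moves between selectors trace a walk from $p$ to $p'$ in $H$. By Lemma 10, it makes exactly one such move, from some $S(e,p)$ to some $S(e',p')$. Both $e$ and $e'$ have the colour of the pair. We check that this move goes from a left part to a left part, or from a right part to a right part.

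- For a link of type 1 this is clear.
- For a move through a vertex $g(u,a,pp')$, the edges $e$ and $e'$ share the endpoint $u$ and have the same colour, so $e=e'$. The move goes from $z_{i-1}$ to $z_i$, where $i\ne i_e$ because that vertex $g$ was not deleted. Hence $i-1<i_e$ if and only if $i<i_e$.
- For a link of type 3, each of the conditions $n_e(b)\ge i_e$ and $n_{e'}(b)\ge i_{e'}$ is equivalent to $\varphi(w)\le b$.

But the source and the sink of each pair are attached to opposite parts. So no such path survives.

**Soundness: if a multicut $Z$ has weight at most $(2-8/q)T$, the game has value at least $\delta$.**

Call $e\in E$ *good* if there is an arc $pp'$ of $H$ such that each of $S(e,p)$ and $S(e,p')$ contains at most one vertex of $Z$. If $e$ is not good, then by Lemma 10 at least $(1-3/q)h$ of its selectors contain two or more vertices of $Z$.

At least $|E|/q$ edges are good, since otherwise $Z$ would have weight more than
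$$2(1-3/q)(1-1/q)\,T>(2-8/q)\,T.$$
So a single arc $pp'$ witnesses goodness for a set $F$ of at least $\mu|E|$ edges. Fix this arc, and let
$$L_u=\{a\in D_u: g(u,a,pp')\in Z\}.$$

Let $e=uw\in F$. Both $S(e,p)$ and $S(e,p')$ meet $Z$. Otherwise a forward path would survive through the uncut selector and the first or last link of type 1. Let the two deleted vertices be $x_i(e,p)$ and $x_{i'}(e,p')$.

- If $i'<i$, a forward path survives through the link $z_{i'}(e,p)\to z_{i'}(e,p')$.
- If $i<i'$, a backward path survives through the link $z_i(e,p)\to z_i(e,p')$.

Thus $i=i'$. Put $i_e=i$ and $a_e=a_i^e$. The forward path through $z_{i-1}(e,p)\to g(u,a_e,pp')\to z_i(e,p')$ must also be cut, so $a_e\in L_u$.

Now let $e,e'\in F$ share an endpoint $w\in\mathcal W$, and suppose that $b=\pi_{e'}(a_{e'})<\pi_e(a_e)$. Then $n_e(b)<i_e$ and $n_{e'}(b)\ge i_{e'}$. So a forward path survives through a link of type 3, a contradiction. Hence all edges $e\in F$ at $w$ give the same label $\pi_e(a_e)$. Assign this label to $w$.

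The weight of $Z$ is at most $2T$, so the average of $|L_u|$ over $\mathcal U$ is at most $2T/(dh|\mathcal U|)=2/\mu$. Thus at most a $\mu/2$ fraction of the vertices $u$ have $|L_u|>4/\mu^2$. All vertices of $\mathcal U$ have the same degree, so at least $\mu|E|/2$ edges $uw\in F$ have $|L_u|\le4/\mu^2$.

Give each $u$ with $L_u\neq\emptyset$ a uniformly random label from $L_u$, and label all remaining vertices arbitrarily. The expected fraction of satisfied edges is at least $(\mu/2)(\mu^2/4)=\delta$. This proves soundness.

**Conclusion.** Let $k=(1+1/q)T$, an integer bounded by a function of $|E|$. Replace each vertex of weight $\omega$ by $\omega$ copies with the same in- and out-neighbours. An inclusion-minimal multicut contains all or none of these copies, so the optimum is unchanged.

By the choice of $q$, we have $(2-\varepsilon)k\le(2-8/q)T$. A $(2-\varepsilon)$-approximation running in time $f(k)n^{O(1)}$ would therefore distinguish the two cases of Lemma 9. This proves Theorem 3. ∎

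**Other versions of the problem.** To apply our algorithms to arc deletion, subdivide every arc and make only the subdivision vertices deletable. In the lower bound, an undeletable non-terminal vertex can be replaced by $2k+1$ deletable copies. For the arc version of the lower bound, split each deletable vertex into an arc, and replace every other arc by $2k+1$ parallel arcs.
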